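\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\sfp}{\mathsf{p}}
\DeclareMathOperator{\T}{T}
\DeclareMathOperator{\Wig}{W}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Infrared Finiteness of Energy Correlators\\ in Massless Quantum Field Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
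\maketitle

\begin{abstract}
We prove that the energy correlators of massless quantum chromodynamics are infrared finite in every order of perturbation theory and for any number of detectors. They are obtained, in the Epstein--Glaser framework, as large-time limits of Wightman functions of the energy--momentum tensor. The limits are independent of the construction of the detectors, symmetric and Poincar\'e covariant. They can be integrated with any H\"older continuous function of the directions, including the collinear and back-to-back configurations. The result also covers pure Yang--Mills theories and the massless $\varphi^4$ and Yukawa models. The proof moves all vertices of a Feynman graph to an explicit complex contour on which no two distinct points are lightlike separated. After a change of gauge on this contour, the soft and collinear regions are controlled by absolute estimates.
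\end{abstract}

\tableofcontents

\section{Introduction}

In a quantum field theory with interacting massless particles, the perturbative scattering matrix is usually infrared (IR) divergent. Perturbative quantum chromodynamics (QCD) is nevertheless compared with collider experiments. The comparison rests on the principle that soft and collinear divergences cancel in quantities which depend only on the flow of energy. The basic quantities of this kind are the energy correlators~\cite{BBEL}; see~\cite{MZ} for a review. A local field, such as a quark current, creates a state from the vacuum, and one correlates the energies which reach infinity in the directions $n_1,\ldots,n_k\in S^2$. In terms of the energy--momentum tensor $\Theta^{\mu\nu}$ the correlators are formally given by~\cite{ST,KS,HM}
\begin{equation}\label{eq:formal}
 (\Omega|O'(x')\,\cE(n_1)\ldots\cE(n_k)\,O(x)\Omega),\qquad
 \cE(n)=\lim_{r\to\infty}r^2\int_0^\infty\rd x^0\,n^i\,\Theta^{0i}(x^0,rn).
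\end{equation}

The cancellation of IR divergences goes back to Bloch and Nordsieck~\cite{BN}, Kinoshita~\cite{Kin}, and Lee and Nauenberg~\cite{LN}. The all-order argument for weighted cross sections is due to Sterman~\cite{St78,St79}, who also identified a H\"older-type condition on the weight. It combines unitarity with power counting near the solutions of the Landau equations. It has recently been brought to a form in which the cancellation is local in momentum space~\cite{CHPR,SV}, and the corresponding analysis of amplitudes in position space is given in~\cite{Erd,ES}. These arguments determine the degree of divergence at each pinch surface. They do not estimate the full integral, in which nested pinch surfaces overlap and the integrand is a product of distributions. In gauge theories, moreover, single graphs in a covariant gauge have collinear divergences of power type, which cancel only by Ward identities~\cite{LS}. For unitary conformal theories, the existence of products of the operators $\cE(n)$ has been related to a bound on the Regge intercept~\cite{KKSZ}. That bound rests on positivity, which does not constrain the individual orders of a perturbation series.

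On the mathematical side, the Wightman functions of massless models are defined in the Epstein--Glaser (EG) approach~\cite{EG} by the weak adiabatic limit. Its existence was shown by Blanchard and Seneor~\cite{BS} for quantum electrodynamics and the $\varphi^4$ model, and by Duch~\cite{Duch} for a class of models which contains the non-abelian gauge theories. This settles the IR problem for observations made at finite times, but gives no access to a scattering experiment. For quantum electrodynamics, inclusive cross sections~\cite{Scharf} and a modified scattering matrix~\cite{Duch2} have been constructed in this framework in low orders.

In the present paper we construct the correlators \eqref{eq:formal} in all orders. Consider massless QCD, or any other massless model satisfying the conditions of Section~\ref{sec:asm}. Let $O,O'$ be gauge-invariant fields and let $\Wig$ denote the Wightman functions. Our main result (Theorem~\ref{thm:main}) states that
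\begin{multline}\label{eq:intro}
 \lim_{t\to\infty}t^{3k}\,\Wig\big(O'(x'),\Theta^{\mu_1\nu_1}(tx_1),\ldots,\Theta^{\mu_k\nu_k}(tx_k),O(x)\big)\\
 =\cE(x',x;n_1,\ldots,n_k)\prod_{j=1}^k\bar n_j^{\mu_j}\bar n_j^{\nu_j}\,\frac{\delta(x_j^0-|\vec x_j|)}{|\vec x_j|^2}
\end{multline}
in the sense of distributions in the region $x_1^0>\ldots>x_k^0>0$, which describes successive measurements. Here $n_j=\vec x_j/|\vec x_j|$ and $\bar n_j=(1,n_j)$. In every order of perturbation theory:
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item the error in \eqref{eq:intro} is $O(t^{-1/2+\delta})$ for every $\delta>0$;
\item $\cE$ is a symmetric distribution on all of $(S^2)^k$, and after smearing in $x,x'$ it is continuous in the H\"older norm $C^\alpha$ for every $\alpha>0$;
\item for smooth weights, $\cE$ can be evaluated at a sharp timelike total momentum.
\end{enumerate}
To our knowledge this is the first mathematical proof of the all-order IR finiteness of jet observables in QCD.

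The proof has three ingredients. The first is a complex contour which interpolates between the Euclidean section and the two sheets of the Schwinger--Keldysh formalism, and which stays as far from lightlike separations as the collinear geometry permits. Its use is in the spirit of the complex metrics of Kontsevich and Segal~\cite{KoSe}. We renormalize on it with Speer's method~\cite{Speer} and Bernstein's functional equation~\cite{Ber}; see~\cite{Bor} for an earlier use of the latter in renormalization. The second is a non-local gauge on the contour in which the gluon propagator decays as fast as a scalar one. Independence of the gauge follows from the usual homotopy argument of the Batalin--Vilkovisky (BV) formalism~\cite{Cos}. These two ingredients show that the left-hand side of \eqref{eq:intro} grows more slowly than any power of $t$. The third is the conservation of $\Theta^{\mu\nu}$, which gains a power of $t$ in the derivative with respect to $\log t$.

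Section~\ref{sec:setting} describes the models and extends the time-ordered products to complex contours. Section~\ref{sec:existence} contains the proof of \eqref{eq:intro}, which is outlined in Section~\ref{sec:idea}. Properties (2) and (3) are proved in Section~\ref{sec:properties}. Appendix~\ref{sec:qcd} verifies our assumptions for QCD and the other models named in the abstract.

The metric has signature $(+---)$, and $\overline V^+$ is the closed future light cone. All statements about formal power series in the coupling constant $e$ are meant coefficient by coefficient, and all constants may depend on the order.

\section{Models and their time-ordered products}\label{sec:setting}

\subsection{Fields}

We consider massless scalar fields $\varphi$, massless spinor fields $\psi$, and gauge fields $A$ in the Feynman gauge. In the BV formalism the gauge sector consists of Lie algebra valued forms $c,A,A^*,c^*$, which are the components of the complex
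\[
 \Omega^0\xrightarrow{\ \rd\ }\Omega^1\xrightarrow{\ \rd\star\rd\ }\Omega^3\xrightarrow{\ \rd\ }\Omega^4 .
\]
Their ghost numbers are $1,0,-1,-2$, and their dimensions are their form degrees. The fields $\varphi,\psi$ have dimensions $1,\frac32$. Their antifields $\varphi^*,\psi^*$ have dimensions $3,\frac52$ and ghost number $-1$. Each matter field forms a two-term complex with its antifield, the differential being the wave or the Dirac operator.

We write $Q$ for the total differential and for the derivation it induces on functionals of the fields. Since $Q$ is linear, every functional in its range vanishes at the zero configuration. The antighost $\bar c$ is absorbed in $A^*$. Operators on the Fock space are obtained by substituting $\star\rd\bar c$ for $A^*$ and zero for the other antifields.

Let
\[
 \sigma(z,z'):=-(z-z')^2,\qquad z,z'\in\C^4 .
\]
The propagator $P$ is a graded-symmetric kernel. Up to constants and internal indices, its components are
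\begin{equation}\label{eq:P}
 P_{\varphi\varphi}=\sigma^{-1},\quad P_{\psi\bar\psi}=\gamma^\mu\partial_\mu\sigma^{-1},\quad
 P_{AA}=\sigma^{-1}\,\rd z^\mu\otimes\rd z'_\mu,\quad P_{cA^*}=\star'\rd'\sigma^{-1}.
\end{equation}
Since $\Box\sigma^{-1}=0$, we have $QP=0$ wherever $\sigma\neq0$.

The interaction is $\cL(g)=\sum_{l\geq1}(eg)^l\cL_l$, where $g$ is the switching function and the $\cL_l$ are Lorentz scalars of dimension $4$ and ghost number $0$. The time-ordered products $\T$ are multilinear maps on local functionals, with values in polynomial functionals of off-shell fields. They satisfy the EG axioms, are Poincar\'e covariant and scale almost homogeneously; see~\cite[Sections 2 and 4]{Duch} and~\cite{DF}.

\subsection{Normalization conditions}\label{sec:asm}

We impose two further conditions. The first is the absence of gauge anomalies.

\medskip\noindent{\bf N.BRST} For every field polynomial $B$ and $\bF=\int(\cL(g)+hB)$, to first order in $h$,
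\begin{equation}\label{eq:ward}
 Q\T(\re^{\ri\bF})=\ri\,\T\Big(\re^{\ri\bF}\otimes\int(\cY+h\,\cY_B+h\,qB)\Big).
\end{equation}
Here $qB$ is a field polynomial, and $\cY,\cY_B$ are polynomials in the fields, $g$ and their derivatives. Both $\cY$ and $\cY_B$ vanish for $g\equiv1$, and $\cY$ also vanishes for $g\equiv0$. The term $\cY$ has the dimension and Lorentz type of $\cL$, and $\cY_B,qB$ have those of $B$. In each case the ghost number is larger by one.

\medskip\noindent{\bf N.S} A compact group $G$ acts on the internal indices of the fields and preserves $Q$, $P$, $\cL$ and $\T$. No nonzero linear combination of the basic fields is $G$-invariant.

\begin{dfn}\label{def:obs}
An \emph{observable} is an even field polynomial $O$ of fixed dimension and ghost number $0$ such that $qO=0$. An \emph{energy--momentum tensor} is a $G$-invariant tensor observable $\Theta^{\mu\nu}$ of dimension $4$ such that $\partial_\mu\Theta^{\mu\nu}=q\cN^\nu$ for some field polynomial $\cN^\nu$.
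\end{dfn}

In QCD, $G$ is the colour group. Appendix~\ref{sec:qcd} recalls why the two conditions hold, and shows that the Noether current of translations can be chosen to satisfy Definition~\ref{def:obs}. From now on we assume both conditions and fix $\Theta^{\mu\nu}$.

\subsection{Definition of energy correlators}

Let $\Wig_\epsilon$ be the vacuum expectation values of products of retarded interacting fields with the switching function $g(\epsilon x)$, where $g$ is a Schwartz function with $g(0)=1$. By~\cite[Sections 3.6, 4.1 and 4.4]{Duch}, the limits $\Wig=\lim_{\epsilon\searrow0}\Wig_\epsilon$ exist as tempered distributions, are independent of $g$, and are Poincar\'e covariant and local. Rescaling $g$ shows that they scale almost homogeneously. The truncated functions are denoted by $\Wig^{\rm c}$.

Let $O,O'$ be observables and $f\in C_c^\infty(\R^8)$. Let $h$ be a tensor-valued test function with compact support in
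\[
 \mathcal O_k:=\{(x_1,\ldots,x_k):x_1^0>\ldots>x_k^0>0\}.
\]
We set $h_t:=t^{-k}h(\cdot/t)$ and define
\begin{multline}\label{eq:Et}
 \cE_t(f,h):=\int\rd^4x'\,\rd^4x\,\rd^4x_1\ldots\rd^4x_k\,f(x',x)\,(h_t)_{\mu_1\nu_1\ldots\mu_k\nu_k}(x_1,\ldots,x_k)\\
 \times\Wig\big(O'(x'),\Theta^{\mu_1\nu_1}(x_1),\ldots,\Theta^{\mu_k\nu_k}(x_k),O(x)\big).
\end{multline}
The function $h$ describes $k$ calorimeters. Their angular sensitivity is
\begin{equation}\label{eq:ray}
 \hat h(n_1,\ldots,n_k):=\int_{\R_+^k}\rd s_1\ldots\rd s_k\,h_{\mu_1\nu_1\ldots\mu_k\nu_k}(s_1\bar n_1,\ldots,s_k\bar n_k)\prod_{j=1}^k\bar n_j^{\mu_j}\bar n_j^{\nu_j}.
\end{equation}
Equation \eqref{eq:intro} says that $\cE_t(f,h)$ converges and that its limit depends on $h$ only through $\hat h$.

\subsection{Time-ordered products on complex contours}\label{sec:contours}

\begin{dfn}
A \emph{contour} is an oriented real four-dimensional submanifold $M\subset\C^4$ with the following properties. The form $\rd^4z$ vanishes nowhere on $M$. The function $\sigma$ is nonzero on pairs of distinct points of $M$, and of each tangent plane of $M$. A continuous branch of $\log\sigma$ with bounded imaginary part has been chosen.
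\end{dfn}

The basic example is the Euclidean section $\ri\R\times\R^3$, with the real branch of $\log\sigma$ and oriented by decreasing $\operatorname{Im}z^0$. For a smooth function on $M$ we define $\partial_\mu f$ by $\rd f=\partial_\mu f\,\rd z^\mu$. These derivatives commute and can be integrated by parts against $\rd^4z$. Hence $Q$ and all local functionals make sense on $M$.

Given a graph $\gamma$, replace $\sigma^{-1}$ by $\sigma^{\lambda_l-1}$ in the propagator \eqref{eq:P} of each line $l$. For large $\operatorname{Re}\lambda_l$ the product of the propagators is a continuous function, both on contours and on the Minkowski space with the Feynman prescription. By Bernstein's theorem~\cite{Ber,Sab} there are a polynomial $\mathsf b\neq0$ and a differential operator $\mathsf D$ with polynomial coefficients such that
\begin{equation}\label{eq:bern}
 \mathsf b(\lambda)\prod_l\sigma_l^{\lambda_l}=\mathsf D(\lambda,z,\partial)\prod_l\sigma_l^{\lambda_l+1}.
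\end{equation}
Thus the product extends to a distribution which is meromorphic in $\lambda$. The renormalized amplitude $\mathcal A_\gamma$ is obtained by taking the constant term at $\lambda_l=0$ in one variable after another and averaging over all orders. It has three properties.
\begin{enumerate}[label=(A\arabic*),leftmargin=*]
\item\label{A1} $\mathcal A_\gamma$ is a finite sum $\sum_\alpha\partial^\alpha\mathsf F_\alpha$, where the $\mathsf F_\alpha$ are polynomials in the positions of the vertices and in the functions $\sigma_l^2(\log\sigma_l)^j$. The polynomials do not depend on the contour. This follows by iterating \eqref{eq:bern}.
\item\label{A2} Suppose that the vertices fall into groups localized in disjoint closed subsets of $M$. Then $\mathcal A_\gamma$ is the product of the amplitudes of the groups and of the propagators joining them. Indeed, the factors depend on disjoint sets of parameters $\lambda_l$, and the joining lines are holomorphic in theirs.
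\item\label{A3} $\mathcal A_\gamma$ is covariant under translations and Lorentz transformations of $M$. Under a dilation by $\rho$ it scales with its canonical dimension, up to terms of the form \ref{A1} multiplied by powers of $\log\rho$.
\end{enumerate}

On the Minkowski space this is Speer's analytic renormalization, which defines time-ordered products $\T^{\rm an}$ satisfying the EG axioms~\cite{Speer,Hepp}; see also~\cite{DFKR}. By the main theorem of renormalization~\cite{DF}, we have $\T(\re^{\ri\bF})=\T^{\rm an}(\re^{\ri\cZ(\bF)})$ for a local map $\cZ$. This map preserves the dimension, the ghost number, and the Poincar\'e and $G$ symmetries, because both systems of products do. We define $\T^M(\re^{\ri\bF})$ on a contour $M$ by the same formula.

The \emph{vertices} of our graphs are the terms of $\cZ(\bF)$. A vertex is \emph{external} if it contains a source function $h$, and \emph{internal} otherwise. Every internal vertex contains a factor $g$ or a derivative of $g$.

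\begin{lem}\label{lem:ward}
Let $M$ be a connected contour which equals the Euclidean section outside a compact set. Then \eqref{eq:ward} holds for $\T^M$, with arbitrary smooth fields and test functions on $M$. It also holds for several terms $h_jB_j$ with disjoint supports, to first order in each $h_j$.
\end{lem}
\begin{proof}
Expand the difference of the two sides in $g$, $h$ and the fields, and polarize. We obtain multilinear forms $\mathcal D^M$. By \ref{A1}, each is a finite sum of integrals of functions $\mathsf F_\alpha$ against derivatives of its arguments. The forms vanish for the Minkowski space.

Suppose that $\mathcal D^\Pi=0$ for a plane $\Pi$ which is a contour. Choose complex linear coordinates in which $\Pi=\R^4$. Let $M'=\{x+\ri\beta(x)\}$, where $\beta$ has bounded derivatives and $\rd\beta$ is small. The graphs of $s\beta$, $0\leq s\leq1$, are then contours. For $f\in C_c^\infty(M')$ consider the entire functions
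\[
 f_j(z)=(j/\pi)^2\int_{M'}\exp\Big(-j\sum_\mu(z^\mu-z'^\mu)^2\Big)f(z')\,\rd^4z' .
\]
They have Gaussian decay on all these graphs and converge to $f$ in the Schwartz topology of $M'$, as in~\cite{BT}. On such functions $\mathcal D^{M'}=\mathcal D^\Pi$ by the Stokes theorem. Hence $\mathcal D^{M'}=0$. The same argument leads from the Minkowski space to a slightly Wick-rotated plane.

The permitted size of $\rd\beta$ is locally uniform in $\Pi$, so the vanishing of $\mathcal D^\Pi$ propagates along continuous paths of planes. The Wick rotation carries it to the Euclidean section, and paths in $M$ carry it to all tangent planes of $M$. Near each of its points, $M$ coincides with a graph $M'$ over the tangent plane. Thus $\mathcal D^M$ vanishes when all the functions $g,h$ are supported close to one point.

We conclude by induction on the number of these functions. After a fine partition of unity, their supports are either all close to one point or fall into two disjoint groups. In the second case the identity follows from the induction hypothesis, the locality of $\cZ$, property \ref{A2} and $QP=0$. Terms with several $h_j$ fall under the second case.
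\end{proof}

\section{Existence of energy correlators}\label{sec:existence}

\subsection{Idea of proof}\label{sec:idea}

A jet which has travelled for a time $t$ occupies a region of length $t$, width $t^{1/2}$ and thickness $1$. This region is a cube of side $t^{1/2}$ seen from a boosted frame. We attach a frame and a scale of this kind to every point, which divides the spacetime into cells. We then shift each point into the complex domain by almost the size of its cell. On the resulting contour the propagators between different cells are smooth, and the ultraviolet singularities are confined to neighbouring cells.

A line from the source to a collinear cell at time $t$ should contribute $t^{-1/2}$ in the units of that cell. There are about $t$ such cells, and at least two lines lead to each group of vertices, so the sum over cells is marginal. This counting is correct for the matter fields and for $\rd A$. It fails for $A$ itself in the Feynman gauge, and we repair it by expressing $A$ through $\rd A$ with a Biot--Savart integral. The outcome is Theorem~\ref{thm:estimate}, which bounds Wightman functions by the size of the test function in the local frames.

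In these frames only one component of a detector $h_t$ is of order one, namely the component along the outgoing light rays. The others are $O(t^{-1/2})$. Conservation of $\Theta^{\mu\nu}$ allows us to slide the large component along the rays, and this gives convergence.

\subsection{Frames}\label{sec:frames}

We write points of the half-space $x^0\geq0$ as
\[
 x=(\sinh a\cosh b,\ \cosh a\sinh b\ n),\qquad a,b\geq0,\quad n\in S^2 .
\]
Then $u:=x^0-|\vec x|=\sinh(a-b)$ and $v:=x^0+|\vec x|=\sinh(a+b)$. Identify $\C^4$ with the $2\times2$ matrices in the usual way, so that $z^2=\det z$. Let $n_\pm$ be the spectral projections of $(0,n)$, so that $x=un_-+vn_+$. We define
\begin{gather*}
 U=\cosh(a-b),\qquad V=\cosh(a+b),\qquad \eta=Un_-+Vn_+,\qquad S=\eta^{1/2},\\
 \rho=(UV)^{1/2},\qquad y=(U/V)^{1/2}.
\end{gather*}
Note that $y$ is comparable to $\re^{-\min(a,b)}$.

The \emph{frame} at $x$ is the system of affine coordinates $w$ defined by $z=x+SwS$. It arises from a boost and a dilation by $\rho$. In the frame, a field of dimension $d$ is boosted and multiplied by $\rho^d$, and its test function is boosted and multiplied by $\rho^{4-d}$. For a test function $f(x_1,\ldots,x_m)$ we express the $j$-th argument in the frame at $x_j$ and take all derivatives in $w$ of order at most $N$ at $w=0$. The supremum of their absolute values over all $x_1,\ldots,x_m$ is denoted by $\|f\|_N$.

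\subsection{Contour}

Fix $a_0\in(0,1)$ and a smooth function $\chi$ such that $0\leq\chi'\leq1$, $\chi(s)=0$ for $s\leq0$, and $\chi(s)=s-a_0/2$ for $s\geq a_0$. For large $R$ and $\kappa\in(0,\frac12]$ let
\[
 H=4\log R,\qquad L=H/\kappa,\qquad \omega(\tau,b)=H\Big(1-\frac{\tau^2}{\kappa^2}\Big)-\frac{b^2}{16H}.
\]
We define $M_\kappa$ as the set of points
\begin{equation}\label{eq:M}
 z=(\sinh\zeta\cosh b,\ \cosh\zeta\sinh b\ n),\qquad \zeta=a+\ri\tau,\quad a=\chi(\omega(\tau,b)),
\end{equation}
where $|\tau|\leq\pi/2$, $b\geq0$ and $n\in S^2$. It is oriented by decreasing $\tau$ and parametrized by
\[
 E=(\sin\tau\cosh b,\ \cos\tau\sinh b\ n)\in\R^4 .
\]
Outside the region $|\tau|<\kappa$, $b<4H$ we have $a=0$ and $z=(\ri E^0,\vec E)$. The function $a$ is non-increasing in $|\tau|$ and satisfies
\begin{equation}\label{eq:lip}
 |\partial_\tau a|\leq2L,\qquad|\partial_ba|\leq\tfrac12 .
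\end{equation}
To $z\in M_\kappa$ we attach the quantities $U,V,\eta,S,\rho,y$ of the real point $(a,b,n)$, and the frame $z+SwS$. This also defines $\|f\|_N$ on $M_\kappa$. We let $\dist(z,z')$ be the path distance on $M_\kappa$ for the metric $\|S^{-1}\rd z\,S^{-1}\|$.

From now on $\mathsf A\lesssim\mathsf B$ means $\mathsf A\leq CL^C\mathsf B$, with $C$ independent of $R,\kappa,\epsilon$ and the points involved. We write $\approx$ if this holds in both directions. \emph{A bound for a field or a kernel on $M_\kappa$ always refers to its frame components and their derivatives in $w$ of every fixed order.} Coordinates near a point of $M_\kappa$ are called \emph{regular} if, at this point, the derivatives of $w$ of every fixed order and the inverse of the Jacobian matrix are $\lesssim1$. Bounds for differential forms can equivalently be checked in regular coordinates.

The following coordinates are regular, the scale factors being frozen at the given point:
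\begin{equation}\label{eq:charts}
 \frac{E}{1+|E|}\ \ (|\tau|\geq1),\qquad(\tau,\sinh b\ n)\ \ (|\tau|\leq1,\ b\leq2),\qquad(\tau,b,n/y)\ \ (|\tau|\leq1,\ b\geq1).
\end{equation}
The first case is clear, since there $\eta=\cosh b$ is comparable to $1+|E|$. In the other two cases $|\partial_\tau\zeta|\geq1$, the derivatives of $\zeta$ are $\lesssim1$, and $|\cosh(\zeta\mp b)|$ are comparable to $U$ and $V$. For $b\leq2$ the matrix $\eta$ is comparable to $\re^a$, and the Jacobian determinant of $z$ is $\partial_\tau\zeta\cosh^2\zeta\cosh(\zeta-b)\cosh(\zeta+b)/\cosh b$. For $b\geq1$ we use $z=\sinh(\zeta-b)n_-+\sinh(\zeta+b)n_+$. A rotation of $n$ by a small angle $\theta$ changes $z$ by an off-diagonal matrix of size $V\theta$ and a diagonal matrix of size $V\theta^2$. In the frame these have sizes $\theta/y$ and $\theta^2/y^2$. The same computation gives $\|S^{-1}\rd\eta\,S^{-1}\|\lesssim\|S^{-1}\rd z\,S^{-1}\|$, so frames at nearby points are comparable.

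\begin{thm}\label{thm:contour}
$M_\kappa$ is a contour with $|\arg\sigma|\leq2\pi$, and for all $z,z'\in M_\kappa$
\begin{equation}\label{eq:lower}
 |\sigma(z,z')|\gtrsim\det(\eta+\eta')\,\min\{1,\dist(z,z')^2\}.
\end{equation}
\end{thm}
\begin{proof}
If $a=a'=0$, then $\sigma=|E-E'|^2$ and \eqref{eq:lower} is immediate. Assume that $a+a'>0$. Write $\zeta_\pm=\zeta\pm\zeta'$, and similarly for $a$, $\tau$ and $b$. Then $|\tau_\pm|\leq\frac\pi2+\frac12$. Let $\theta$ be the angle between $n$ and $n'$. We have
\[
 -\sigma=\cos^2\tfrac\theta2\,(u-u')(v-v')+\sin^2\tfrac\theta2\,(u-v')(v-u'),
\]
where now $u=\sinh(\zeta-b)$ and $v=\sinh(\zeta+b)$. The addition formulas give
\begin{align*}
 \sigma&=\cos^2\tfrac\theta2\,\sigma_-+\sin^2\tfrac\theta2\,\sigma_+,&
 \sigma_\pm&=(\cosh b_\mp+\cosh\zeta_+)(\cosh b_\pm-\cosh\zeta_-),\\
 \det(\eta+\eta')&=\cos^2\tfrac\theta2\,\Delta_-+\sin^2\tfrac\theta2\,\Delta_+,&
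 \Delta_\pm&=(\cosh b_\mp+\cosh a_+)(\cosh b_\pm+\cosh a_-).
\end{align*}

\emph{Moduli.} The first factor of $\sigma_\pm$ equals $2\cosh\frac{\zeta_++b_\mp}2\cosh\frac{\zeta_+-b_\mp}2$. Its modulus is at least $\cos^2\frac{\tau_+}2$ times the first factor of $\Delta_\pm$. The second factor equals $2\sinh\frac{b_\pm+\zeta_-}2\sinh\frac{b_\pm-\zeta_-}2$. By \eqref{eq:lip},
\begin{equation}\label{eq:aminus}
 |a_-|\leq2L|\tau_-|+\tfrac12|b_-| .
\end{equation}
Since $|b_-|\leq b_+$, both $|b_\pm+\zeta_-|$ and $|b_\pm-\zeta_-|$ are $\gtrsim|b_\pm|+|\tau_-|$. Using $|\sinh(s+\ri s')|^2=\sinh^2s+\sin^2s'$ we obtain
\begin{equation}\label{eq:moduli}
 |\sigma_\pm|\gtrsim\Delta_\pm\min\{1,b_\pm^2+\tau_-^2\}.
\end{equation}

\emph{Arguments.} We show that $\sigma_-$ and $\sigma_+$ cannot cancel. We may assume $\sigma_-\neq0$. For $s\geq\cosh b_-$ let $\alpha(s)=\arg(s-\cosh\zeta_-)$ and $\beta(s)=\arg(s+\cosh\zeta_+)$. Both functions tend monotonically to $0$ as $s\to\infty$. Their signs are those of $-a_-\tau_-$ and $\tau_+$. Moreover,
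\begin{equation}\label{eq:args}
 \arg\sigma_--\arg\sigma_+=[\alpha(\cosh b_-)-\alpha(\cosh b_+)]-[\beta(\cosh b_-)-\beta(\cosh b_+)].
\end{equation}
Comparison with $s=1$ gives $|\beta|\leq2|\arg\cosh\frac{\zeta_+}2|\leq|\tau_+|$. If $\cosh a_-\cos\tau_-\leq\cosh b_-$, then $|\alpha|\leq\pi/2$. Otherwise $|a_-|>|b_-|$, so $|a_-|\leq4L|\tau_-|$ by \eqref{eq:aminus}. Comparison with $1-\cosh\zeta_-=-2\sinh^2\frac{\zeta_-}2$ then gives
\[
 \pi-|\alpha|\geq2\arctan\frac{|\tan(\tau_-/2)|}{|\tanh(a_-/2)|}\geq2\arctan\frac1{4L}.
\]

If $a_-\tau_-\tau_+\leq0$, the two brackets in \eqref{eq:args} have the same sign, so their difference has modulus at most $\pi-1/(4L)$. If $a_-\tau_-\tau_+>0$, we may assume that $a>a'$ and $|\tau|>|\tau'|$. Then $|\tau|<\kappa$, and the monotonicity of $a$ in $|\tau|$ gives $a_-\leq\frac12|b_-|$. Hence $|\alpha|\leq\pi/2$ and $|\beta|\leq1$. In both cases the angle between $\sigma_-$ and $\sigma_+$ is at most $\pi-1/(4L)$. Therefore
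\begin{equation}\label{eq:nocancel}
 |\sigma|\gtrsim\cos^2\tfrac\theta2\,|\sigma_-|+\sin^2\tfrac\theta2\,|\sigma_+| .
\end{equation}
Choosing $\arg\sigma$ between $\arg\sigma_-$ and $\arg\sigma_+$ defines the required branch. It vanishes for $a=a'=0$.

\emph{Conclusion.} If $|\tau_-|+|b_-|\geq1/L$, then \eqref{eq:lower} follows from \eqref{eq:moduli} and \eqref{eq:nocancel}. Otherwise $|a_-|\leq2$ and $\Delta_-\approx\rho^2$. With $r=\cosh a\sinh b$ we have
\[
 0\leq\Delta_+-\Delta_-=4\sinh a\sinh a'\sinh b\sinh b'\leq4rr',\qquad\Delta_+\min\{1,b_+^2\}\gtrsim rr'.
\]
Let $s=\tau_-^2+b_-^2+\theta^2rr'/\rho^2$. Then $|\sigma|\gtrsim\rho^2s$, $\det(\eta+\eta')\lesssim\rho^2(1+s)$ and $\dist(z,z')^2\lesssim s$. This proves \eqref{eq:lower}, which also shows that $\sigma\neq0$ on the tangent planes.
\end{proof}

\subsection{Auxiliary coordinates}

We now identify the cells of $M_\kappa$ with the Whitney cells of $\R^4$ relative to a two-sphere.

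\begin{lem}\label{lem:X}
There are a diffeomorphism $X:M_\kappa\to\R^4$, a round two-sphere $\Sigma\subset\R^4$ of radius $\lesssim1$, and a number $\ell_0\gtrsim R^{-4}$ with the following properties. Let
\[
 \ell(X)=\ell_0+\dist(X,\Sigma),\qquad D(X,X')=|X-X'|+\ell+\ell',\qquad\sfp(X,X')=\ell\ell'/D^2 .
\]
Then $X/\ell$ are regular coordinates, $\ell\approx y(1+\re^{-5H}|E|)$, and
\begin{equation}\label{eq:p}
 \rho\rho'/\det(\eta+\eta')\lesssim\sfp(X,X').
\end{equation}
\end{lem}
\begin{proof}
The function $\mu=-\log(\re^{-\omega}+\re^{-b})$ of $\xi=(\tau,b)\in\R^2$ is concave and differs from $\min(\omega,b)$ by at most $\log2$. Let $\xi_0$ be its maximum point. Choose a non-decreasing function $\tilde\chi$ with bounded derivatives which vanishes on $(-\infty,1]$, is constant on $[\mu(\xi_0)-1,\infty)$, and differs from the identity by a bounded amount in between. Set $\tilde\mu=\tilde\chi(\mu)$. Then $\re^{-\tilde\mu}$ is comparable to $y$. The function $\tilde\mu$ is supported in $\{|\tau|<\kappa,\ 1<b<4H\}$, is non-increasing along rays from $\xi_0$, and is constant on a disc of radius $\gtrsim1$ around $\xi_0$. Hence
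\[
 \Psi(\xi)=\xi_0+\re^{-\tilde\mu(\xi)}(\xi-\xi_0)
\]
is a diffeomorphism, equal to the identity outside $\supp\tilde\mu$. Its derivatives are $\lesssim y$. The matrix $\re^{\tilde\mu}\rd\Psi$ has determinant $1-(\xi-\xi_0)\cdot\nabla\tilde\mu\geq1$, so $(\rd\Psi)^{-1}\lesssim1/y$.

Let $E'\in\R^4$ be the point with parameters $(\Psi(\xi),n)$, and put
\[
 X=\big(\operatorname{arsinh}|E'|+\re^{-5H}|E'|\big)\,E'/|E'| .
\]
Let $\Sigma$ be the image of $\{\xi_0\}\times S^2$ and let $\ell_0=\re^{-\tilde\mu(\xi_0)}$. The map $E'\mapsto X$ converts the local scale $1+|E'|$ to $1+\re^{-5H}|E'|$, with distortion $\lesssim1$. For $|E|\leq\re^{5H}$ we have $\ell\approx\ell_0+|\Psi(\xi)-\xi_0|\approx y$. For $|E|\geq\re^{5H}$ we have $y=1$ and $\ell\approx\re^{-5H}|E|$. Comparison with \eqref{eq:charts} shows that $X/\ell$ are regular.

To prove \eqref{eq:p}, note that $D\lesssim\ell+\ell'+\theta$. If $|E|,|E'|\leq\re^{5H}$ (primes now refer to the second point), we use $\rho\rho'=VV'yy'$ and
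\[
 \det(\eta+\eta')\geq\cos^2\tfrac\theta2\,(UV'+U'V)+\sin^2\tfrac\theta2\,VV'\gtrsim VV'(y^2+y'^2+\theta^2).
\]
If $|E'|\geq\max\{|E|,\re^{5H}\}$, then $D\lesssim\ell'$, $\rho'\approx\re^{5H}\ell'$ and $\rho=yV\lesssim\re^{5H}\ell$. In this case we use $\det(\eta+\eta')\geq\rho'^2$.
\end{proof}

\begin{lem}\label{lem:conv}
We have $\sfp\leq1$ and $\sfp(X,X'')\,\sfp(X'',X')\leq4\sfp(X,X')$. For $0<s'<s\leq1$,
\begin{equation}\label{eq:conv}
 \int\sfp(X,X'')^s\,\sfp(X'',X')^s\,\frac{\rd^4X''}{\ell''^4}\lesssim R^{8(1-s')}\,\sfp(X,X')^{s'} .
\end{equation}
\end{lem}
\begin{proof}
By symmetry we may assume that $D:=D(X,X'')\leq D(X'',X')$. Then $D(X,X')\leq2D(X'',X')$, which gives
\[
 \sfp(X,X'')\,\sfp(X'',X')\leq4\,\sfp(X,X')\,(\ell''/D)^2 .
\]
Consider the set on which $D/\ell''\in[2^i,2^{i+1})$ and $D/\ell\in[2^j,2^{j+1})$, where $i,j\geq0$. On it the integrand is at most $4\,\sfp(X,X')^{s'}4^{-is'}2^{-(i+j)(s-s')}$. Since $\Sigma$ is two-dimensional, the measure of this set with respect to $\rd^4X''/\ell''^4$ is $\lesssim\min\{4^i,\ell_0^{-2}\}\lesssim4^{is'}R^{8(1-s')}$. It remains to sum over $i$ and $j$.
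\end{proof}

Fix $r_0=L^{-C_0}$, where $C_0$ is sufficiently large for the order under consideration. Cover $\R^4$, with bounded overlap, by balls $|X-X_i|<r_0\ell(X_i)$, which we call \emph{cells}. Let $\chi_i\lesssim1$ be a subordinate partition of unity. Two cells are \emph{adjacent} if the balls with doubled radii meet. Along a chain of boundedly many adjacent cells the frames are comparable, $\ell\approx\ell'$ and $\sfp\approx1$. Sums over cells of the quantities below are $\lesssim$ the corresponding integrals with respect to $\rd^4X/\ell^4$.

\begin{lem}\label{lem:prop}
For $|X-X'|\geq r_0\ell/2$ the kernels $P_{\varphi\varphi}$, $P_{\psi\bar\psi}$ and $(\rd\otimes\rd)P_{AA}$ are $\lesssim\sfp$. Moreover, $P_{AA}\lesssim R^C\sfp$ and $P_{cA^*}\lesssim R^C(\ell'/\ell)\,\sfp$.
\end{lem}
\begin{proof}
Let $\bar S=(\eta+\eta')^{1/2}$. The matrices $S\bar S^{-1}$, $S'\bar S^{-1}$, $S^{-1}zS^{-1}$ and $S'^{-1}z'S'^{-1}$ have norm at most $1$. Hence $\bar S^{-1}(z-z')\bar S^{-1}$ is bounded. Its determinant has modulus $\gtrsim1$ by \eqref{eq:lower}, so its inverse is $\lesssim1$. It follows that the four matrices
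\begin{equation}\label{eq:four}
 S_1(z-z')^{-1}S_2,\qquad S_1,S_2\in\{S,S'\},
\end{equation}
are $\lesssim1$. The derivatives in $w,w'$ of these matrices and of $\log\sigma$ are polynomials in their entries.

In spinor notation the two-point functions of $\varphi$, $\psi$ and $\rd A$ are, up to constants, $(z-z')^{\otimes j}/\sigma^{j+1}$ with $j=0,1,2$. For $\rd A$ only the pairing of the self-dual with the anti-self-dual part is nonzero off the diagonal. The frame components are $\rho\rho'/\sigma$ times the $j$-th tensor power of $(\rho\rho'/\sigma)S^{-1}(z-z')S'^{-1}$. Up to sign, the last matrix is the adjugate of one of the matrices \eqref{eq:four}. Now the first claim follows from \eqref{eq:lower} and \eqref{eq:p}.

The frame components of $P_{AA}$ and $P_{cA^*}$ are $\lesssim\rho\rho'/(yy'|\sigma|)$ and $\lesssim\rho'^2/|\sigma|$, respectively. The second claim follows because $1/y$, $\rho/\ell$ and $\ell/\rho$ are $\lesssim R^C$.
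\end{proof}

\subsection{Change of gauge}

\begin{thm}\label{thm:gauge}
There is a smooth graded-symmetric kernel $\Gamma$ on $M_\kappa\times M_\kappa$, pairing $c$ with $A$, with the following properties. Let $P'=P-Q\Gamma$ and $\delta\in(0,1)$.
\begin{enumerate}[label=(\Alph*),leftmargin=*]
\item For $|X-X'|\geq r_0\ell/2$ we have $P'_{AA}\lesssim R^\delta\sfp^{1-\delta}$ and $P'_{cA^*}\lesssim(\ell'/\ell)\,\sfp$. The other components of $P'$ are those of $P$.
\item $Q\Gamma\lesssim R^\delta$ for $|X-X'|\leq\ell/2$.
\item $\Gamma_{cA}\lesssim R^C(\ell'/\ell)^{1/3}\sfp^{1/3}$ everywhere.
\end{enumerate}
\end{thm}
\begin{proof}
Let $P^{\rm near}$ be the sum of $(\chi_i\otimes\chi_j)P$ over pairs of adjacent cells, and let $P^{\rm far}=P-P^{\rm near}$. The kernel $P^{\rm far}$ is smooth and satisfies the bounds of Lemma~\ref{lem:prop} everywhere. Here we use that all components of $P$ are $\lesssim1$ when $r_0\ell/2\leq|X-X'|\leq Cr_0\ell$. For the same reason, $J=QP^{\rm far}$ is $\lesssim1$. It is supported in pairs of adjacent cells.

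Let $K$ be the Biot--Savart operator in the coordinates $X$,
\[
 (K\beta)(X)=\frac1{2\pi^2}\int\frac{\iota_{X-X'}\beta(X')}{|X-X'|^4}\,\rd^4X' .
\]
We have $\rd K+K\rd=1$ on smooth forms which, together with their derivatives, are $O(|X|^{-s})$ for some $s>1$. To estimate $K\beta$ we split the integral smoothly at $|X-X'|\sim\ell/2$. We let derivatives act on $\beta$ in the inner part and on the kernel in the outer part. This shows that, on frame bounds for $j$-forms, $K$ acts like the kernel
\begin{equation}\label{eq:K}
 (\ell/D)^{j-1}(\ell'/D)^{4-j}\ \rd^4X'/\ell'^4 .
\end{equation}

Let $\mathsf K$ be the operator on the complex of fields which equals $K:\Omega^1\to\Omega^0$ on $A$ and vanishes on all other components. The operator $\varpi=1-Q\mathsf K-\mathsf KQ$ vanishes on $c$, equals $K\rd$ on $A$, and is the identity on the other components. On kernels we set
\[
 \mathsf K_2=\tfrac12\big(\mathsf K\otimes(1+\varpi)+(1+\varpi)\otimes\mathsf K\big),\qquad\text{so that}\qquad Q\mathsf K_2+\mathsf K_2Q=1-\varpi\otimes\varpi .
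\]
Define $\Gamma=\mathsf K_2P^{\rm far}$. Then
\begin{equation}\label{eq:Pprime}
 P'=P^{\rm near}+(\varpi\otimes\varpi)P^{\rm far}+\mathsf K_2J .
\end{equation}

The second term of \eqref{eq:Pprime} has no $cA^*$ component, and its $AA$ component is $(K\otimes K)(\rd\otimes\rd)P^{\rm far}_{AA}$. For $j=2$ the kernel \eqref{eq:K} is bounded by $\sfp$. Lemma~\ref{lem:prop} and two applications of \eqref{eq:conv} therefore bound this component by $R^\delta\sfp^{1-\delta}$. The third term has only the component $(K\otimes1)J_{AA^*}$ and its transpose. By \eqref{eq:K} with $j=1$, it is $\lesssim(\ell'/D)^3\leq(\ell'/\ell)\,\sfp$. This proves (A).

Both bounds also hold near the diagonal. Since $Q\Gamma=P^{\rm far}-(\varpi\otimes\varpi)P^{\rm far}-\mathsf K_2J$, they give (B) on pairs of points joined by a bounded chain of adjacent cells, where $P^{\rm far}\lesssim1$. \emph{Statement (B) is to be read, and will be used, only for such pairs.}

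Finally, $(1\otimes(1+\varpi))P^{\rm far}_{AA}\lesssim R^C\sfp^{2/3}$ by \eqref{eq:conv}. Up to factors $\lesssim R^C$, we may replace $\ell$ by $1+|X|$, $D$ by $\ell+\ell'$, and $\sfp$ by $\min\{\ell/\ell',\ell'/\ell\}$. Applying \eqref{eq:K} with $j=1$ and summing over dyadic shells, we get $\Gamma_{cA}\lesssim R^C\min\{1,\ell'/\ell\}^{2/3}$, which is (C). These bounds also show that $K$ has only been applied to forms with the required decay.
\end{proof}

\subsection{Power counting}

From now on $g$ is a real Schwartz function such that
\[
 g(x)=\exp\big(1-(1-x^0)^{1/2}-\vec x^{\,2}\big)\qquad\text{for }x^0\leq\tfrac12 .
\]
For $\epsilon\leq\re^{-6H}$ this formula defines $g(\epsilon z)$ as a holomorphic function near $M_\kappa$. On $M_\kappa$ this function is $\lesssim1$ and decays faster than any power of $\epsilon\ell$. Moreover, $g(\epsilon z)-1\lesssim R^C\min\{1,\epsilon\ell\}$.

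Let $B_1,\ldots,B_m$ be Lorentz multiplets of observables. At least one of them is designated as a \emph{source}, and all those which are not sources are assumed to be $G$-invariant. Let $f$ be a test function on $M_\kappa^m$, supported at pairwise distinct points with $a+b\leq H$, and such that the sources stay in a fixed bounded range of $(a,b)$. We denote by $I^\epsilon_\kappa(f)$ the sum of the connected graphs on $M_\kappa$ with external vertices $B_1,\ldots,B_m$, smeared with $f$ and evaluated at the zero field configuration.

\begin{thm}\label{thm:power}
For every $\delta>0$ there is $N$ such that
\[
 \limsup_{\epsilon\searrow0}|I^\epsilon_\kappa(f)|\lesssim R^\delta\|f\|_N,\qquad\sup_\epsilon|I^\epsilon_\kappa(f)|\lesssim R^C\|f\|_N .
\]
If one of the $B_j$ is replaced by a polynomial $qB$ of ghost number $0$, then $\lim_{\epsilon\searrow0}I^\epsilon_\kappa(f)=0$.
\end{thm}
\begin{proof}
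For a smooth kernel $\mathsf C$, let $\partial_{\mathsf C}$ be the operator which contracts two fields of a functional with $\mathsf C$. Graphs with the propagator $P_s=P-sQ\Gamma$, $0\leq s\leq1$, are defined by applying $\exp(-s\partial_{Q\Gamma})$ to $\T^{M_\kappa}(\re^{\ri\bF})$. Thus each of their lines is either a renormalized line $P$ or a smooth line $-sQ\Gamma$.

\emph{Step 1: reduction to a sum over cells.} Localize each vertex in a cell with the partition of unity. Group the vertices into clusters according to the connected components of the adjacency relation. By \ref{A2}, a line between different clusters is the smooth function $P_s$. Express the renormalized amplitude of each cluster in the frame of one of its points. By \ref{A1} and \ref{A3} it is a distribution of bounded order, with a bound $\lesssim(1+\log\rho)^C\lesssim\log^C(2+|X|)$. The internal vertices are scalars of dimension $4$, so the change of frame produces no other factors for them. For the external vertices these factors are included in $\|f\|_N$.

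Hence the localized graph is bounded by $\|f\|_N$ times a product of three kinds of factors: the logarithms, the bounds for the functions $g$ at the vertices, and one bound for each line. For lines inside a cluster we have $\sfp\approx1$ and $\ell\approx\ell'$. By Theorem~\ref{thm:gauge}(B), we may therefore use for them the same bounds as for lines between clusters.

The only fields of nonzero ghost number which are contracted are $c$ and $A^*$. So at a vertex of ghost number $0$, the factors $\ell'/\ell$ carried by the ghost lines cancel. The sources range over $\lesssim1$ cells, all with $\ell\approx1$. By Lemma~\ref{lem:conv}, the product of the factors $\sfp$ along a path from a source to a vertex at $X$ is $\lesssim(1+|X|)^{-1}$. In a connected graph, an arbitrarily small power of each $\sfp$ therefore absorbs the logarithms.

For $s=0$ we use Lemma~\ref{lem:prop}, keep only the lines of a spanning tree, and integrate over the vertices with \eqref{eq:conv} for $X=X'$. This gives the second bound of the theorem.

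\emph{Step 2: graphs with the propagator $P'$.} Collect the terms which have the same underlying multigraph. Suppose that the removal of one line separates a set of vertices from all the sources. These vertices and all propagators are $G$-invariant. Contracting the internal indices within the set thus yields a $G$-invariant vector attached to the removed line, and this vector vanishes by {\bf N.S}.

We may therefore assume that the graph obtained by identifying all sources is connected and has no bridge. Such a graph has an ear decomposition: it is built from the source vertex by successively attaching paths whose interior vertices are new and whose endpoints, possibly equal, are old. By Lemma~\ref{lem:prop} and Theorem~\ref{thm:gauge}, each line contributes $R^\delta\sfp^{1-2\delta}$ once the logarithms are absorbed. We integrate over the interior vertices of the last path using \eqref{eq:conv}. The result is $\lesssim R^{C_1\delta}$, uniformly in the endpoints, with $C_1$ depending only on the graph. We remove this path and continue. Since $\delta$ is arbitrary, the connected graphs with the propagator $P'$ are $\lesssim R^\delta\|f\|_N$, uniformly in $\epsilon$.

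\emph{Step 3: independence of the gauge.} The operator $\partial_{Q\Gamma}$ commutes with $Q$ and $\partial_\Gamma$, and up to sign it is their graded commutator. Since functionals in the range of $Q$ vanish at the zero configuration,
\[
 \frac{\rd}{\rd s}\,\re^{-s\partial_{Q\Gamma}}\T^{M_\kappa}(\re^{\ri\bF})\Big|_0=\pm\,\partial_\Gamma\,\re^{-s\partial_{Q\Gamma}}\,Q\T^{M_\kappa}(\re^{\ri\bF})\Big|_0 .
\]
We apply Lemma~\ref{lem:ward} and pass to the logarithm of the generating functional. It follows that the derivative in $s$ of the sum of connected graphs is a sum of graphs with one line $\Gamma$ and one vertex of ghost number $1$, which comes from $\cY$ or $\cY_{B_j}$. By conservation of the ghost number these two lie in the same component, so the graphs are connected.

Let this vertex be at $X_1$, and let the $A$-end of $\Gamma$ be at $X_2$. All lines are $\lesssim R^C\sfp^{1/3}$, with an additional factor $(\ell'/\ell)^{1/3}$ for the ghost lines and for $\Gamma$. For the ghost lines this holds because $(\ell'/\ell)\sfp\leq1$. The additional factors multiply to $(\ell(X_2)/\ell(X_1))^{1/3}$. A path from a source to $X_2$ contributes a factor $\lesssim\ell(X_2)^{-1/3}$. The vertex at $X_1$ vanishes for $g\equiv1$, so it contributes $R^C\min\{1,\epsilon\ell(X_1)\}$. Apart from the logarithms, the localized graph is therefore $\lesssim R^C\epsilon^{1/3}\|f\|_N$. Because of the decay of $g(\epsilon z)$ at the internal vertices, the logarithms and the sum over cells cost only a factor $R^C|\log\epsilon|^C$.

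Thus the sums of connected graphs with the propagators $P$ and $P'$ differ by a quantity which tends to zero with $\epsilon$. Together with Step 2 this proves the first bound.

For the last claim, evaluate the identity of Lemma~\ref{lem:ward} at the zero configuration, with $B$ as one of the external vertices. It expresses $I^\epsilon_\kappa(f)$ through connected graphs with the vertex $B$, of ghost number $-1$, and one vertex of ghost number $1$ which vanishes for $g\equiv1$. The preceding estimate applies, with $X_2$ the position of $B$.
\end{proof}

\subsection{Return to real points}

Fix $m'\in\{0,\ldots,m\}$. A configuration $(x_1,\ldots,x_m)$ is \emph{admissible} if
\[
 x_j\notin x_i-\overline V^+\quad\text{for }i<j\leq m',\qquad x_i\notin x_j-\overline V^+\quad\text{for }m'<i<j .
\]
At such configurations, a product of $m$ interacting fields equals the anti-time-ordered product of the first $m'$ fields times the time-ordered product of the others.

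\begin{thm}\label{thm:estimate}
Let $B_1,\ldots,B_m$ be as in Theorem~\ref{thm:power}, and fix $a_0$, $\delta>0$ and a compact set $\mathcal K$. There are $C$ and $N$ such that
\[
 |\Wig^{\rm c}(B_1,\ldots,B_m)(f)|\leq CR^\delta\|f\|_N
\]
for all $R\geq1$ and all test functions $f$ supported at admissible configurations in which $x_j^0>0$, $a(x_j)\geq a_0$, $|x_j|\leq R$, and the sources lie in $\mathcal K$. If one of the $B_j$ is replaced by $qB$, the left-hand side vanishes.
\end{thm}
\begin{proof}
We may assume that $R$ is large. A point $x=(a,b,n)$ with $a\geq a_0$ and $|x|\leq R$ satisfies $a+b\leq H/2$. Exactly two points of $M_\kappa$ have these values of $a,b,n$, namely those with
\[
 \tau=\pm\kappa\,\big(1-(a+a_0/2+b^2/16H)/H\big)^{1/2}.
\]
Let $z_j(x_j,\kappa)$ be the point with $\tau<0$ for $j\leq m'$ and the point with $\tau>0$ for $j>m'$. In the frame at $x_j$, the difference $z_j-x_j$ and its derivatives in $x_j$ are $O(\kappa)$, and the Jacobian matrix of $x_j\mapsto z_j$ has a bounded inverse. These bounds are uniform in $R$. For an integer $N'$, to be chosen later, define a test function on $M_\kappa^m$ by the almost analytic extension
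\[
 f_\kappa(z)=\sum_{|\alpha|\leq N'}\frac{\partial^\alpha f(x)}{\alpha!}\,(z-x)^\alpha .
\]

We first show that for small fixed $\epsilon$, up to an overall sign,
\begin{equation}\label{eq:real}
 \Wig^{\rm c}_\epsilon(f)=\lim_{\kappa\searrow0}I^\epsilon_\kappa(f_\kappa).
\end{equation}
At admissible configurations the product of retarded fields is generated by $\T(\re^{\ri\bF'})^{-1}\T(\re^{\ri\bF})$, where the first $m'$ fields appear in $\bF'$ and the others in $\bF$. So $\Wig^{\rm c}_\epsilon(f)$ is a sum of connected graphs whose vertices lie on a forward and a backward copy of the Minkowski space. We regularize all lines as in Section~\ref{sec:contours}, including the Wightman lines which join the two sheets. Multiplication by Wightman lines needs no renormalization~\cite{EG}, so the amplitudes are holomorphic in their parameters. Hence $\Wig^{\rm c}_\epsilon(f)$ is still given by the constant term at $\lambda=0$.

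Let $\operatorname{Re}\lambda$ be large, so that the integrands are continuously differentiable. If a vertex is not in the causal past of any other vertex, its lines do not depend on its sheet, while the two sheets carry opposite signs. Applying this to the latest vertex beyond the spacelike surface $a=\chi(\omega(0,b))$, we can restrict all integrations to the past of this surface. The external points lie in this past. Next, by the Stokes theorem and our choice of $g$, we can rotate the half-spaces $x^0<0$ of the forward and backward sheets to $z^0\in\ri\R_+$ and $z^0\in-\ri\R_+$, respectively. The result is a folded manifold $M_0$.

If the part $|\tau|\leq\kappa$ of $M_\kappa$ is parametrized by $\tau/\kappa$, then $M_\kappa$ converges to $M_0$ with bounded Jacobians. The set of pairs in $M_0$ with $\sigma\neq0$ is connected. Indeed, the earlier point of a timelike pair can be moved into the past along its sheet and then into the Euclidean part, and a spacelike pair can be moved to $x^0=0$. The branches of $\log\sigma$ agree on Euclidean pairs, so the branch on $M_\kappa$ converges to the one on $M_0$. Dominated convergence gives \eqref{eq:real} for the regularized graphs with large $\operatorname{Re}\lambda$. By \eqref{eq:bern} the convergence extends to the meromorphic continuations, multiplied by a fixed polynomial, and hence to the constant terms.

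On the union of the manifolds $\{\kappa\}\times M_\kappa^m$ we have
\[
 \rd(f_\kappa\,\rd^{4m}z)=\sum_{|\alpha|=N'}\frac{(z-x)^\alpha}{\alpha!}\,\rd(\partial^\alpha f(x))\wedge\rd^{4m}z=:f'_\kappa\,\rd\kappa\wedge\rd^{4m}z .
\]
Taylor polynomials are invariant under affine changes of coordinates, so they can be computed in the frames. This gives
\[
 \|f_\kappa\|_N+\kappa^{-N'}\|f'_\kappa\|_N\leq C\|f\|_{N+N'+1},
\]
with $C$ independent of $R$ and $\kappa$. All other factors of a regularized graph are holomorphic. The Stokes theorem, meromorphic continuation and \eqref{eq:real} yield
\[
 \pm\Wig^{\rm c}_\epsilon(f)=I^\epsilon_{1/2}(f_{1/2})-\int_0^{1/2}I^\epsilon_\kappa(f'_\kappa)\,\rd\kappa .
\]
The constants in Theorem~\ref{thm:power} have the form $C(H/\kappa)^C$. We choose $N'$ larger than this exponent. The second bound of that theorem then justifies the use of the Fatou lemma as $\epsilon\searrow0$, and the first gives $|\Wig^{\rm c}(f)|\leq CH^CR^\delta\|f\|_{N+N'+1}$. Since $H=4\log R$, this is the desired estimate. The last claim follows by dominated convergence.
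\end{proof}

\subsection{Large-time limit}\label{sec:limit}

\begin{thm}\label{thm:main}
Suppose that {\bf N.BRST} and {\bf N.S} hold. Let $\Theta^{\mu\nu}$ be an energy--momentum tensor, let $O,O'$ be observables and let $k\geq1$. There is a unique formal power series $\cE$ of distributions on $\R^8\times(S^2)^k$ such that, in every order of perturbation theory,
\[
 \cE_t(f,h)=\cE(f,\hat h)+O(t^{-1/2+\delta})\qquad\text{as }t\to\infty
\]
for all $f\in C_c^\infty(\R^8)$, all $h\in C_c^\infty(\mathcal O_k)$ and all $\delta>0$.
\end{thm}
\begin{proof}
Assume first that $f$ is supported at positive times. We regard $O$ and $O'$ as the sources and take $m'=1$. Expand \eqref{eq:Et} in truncated functions, and let $\cE_t^{\rm s}(h)$ be the sum of the terms in which every factor contains a source. For large $t$ all configurations in the support of $f\otimes h_t$ are admissible. They satisfy $a\geq a_0$ for some $a_0>0$, because $a\geq x^0/V$. Applying Theorem~\ref{thm:estimate} to one factor after another, we get
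\begin{equation}\label{eq:apriori}
 |\cE^{\rm s}_t(h)|\leq Ct^\delta\|h_t\|_N .
\end{equation}
Since $\partial_\mu\Theta^{\mu\nu}=q\cN^\nu$, the same theorem shows that $\cE^{\rm s}_t(h)=0$ if, in one of its variables, $h$ has the form $\rd\Xi\otimes\rd x^0$ with $\Xi$ supported at admissible configurations.

\emph{Size of the detectors.} It suffices to discuss one variable. Since $\Theta^{\mu\nu}$ has dimension $4$, the frame components of $h_t=t^{-1}h(\cdot/t)$ are its values on the unit vectors of the boosted frame. Away from the light cone, $y$ and $\rho/t$ are comparable to $1$, and $h_t$ is $O(t^{-1})$. Near the cone, $V$ is comparable to $t$, so
\[
 y^{-2}\leq Ct/U\leq Ct .
\]
There the functions $u/U$, $v/V$ and $n/y$, with frozen denominators, have bounded frame derivatives. The forms $\rd u$, $\rd v$ and $|\vec x|\,\rd n$ have sizes $y$, $y^{-1}$ and $1$ on the unit frame vectors. Expand $h$ in products of these forms. The term $\rd v\otimes\rd v$ contributes $O(t^{-1}y^{-2})=O(1/U)$, and all other terms contribute $O(t^{-1}y^{-1})=O(t^{-1/2})$. The coefficient of $\rd v\otimes\rd v$ is $\frac14h_{\mu\nu}\bar n^\mu\bar n^\nu$. If it vanishes on the cone, we call $h$ \emph{negligible}. In that case the coefficient supplies an additional factor $u/t$. We conclude that
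\begin{equation}\label{eq:size}
 \|h_t\|_N\leq C\|h\|_{C^N},\qquad\|h_t\|_N=O(t^{-1/2})\quad\text{if $h$ is negligible in one variable.}
\end{equation}

Each term of $\cE_t-\cE^{\rm s}_t$ contains a Wightman function of $j\geq1$ detectors alone. By scaling, this factor is $O(t^{-j}\log^Ct)$. With \eqref{eq:apriori} and \eqref{eq:size} for the remaining factors, this gives $\cE_t(f,h)-\cE^{\rm s}_t(h)=O(t^{-1+\delta})$.

\emph{Sliding along the rays.} By a partition of unity we may assume that $h$ is supported in a set $\{x_j^0\in\mathcal I_j,\ j=1,\ldots,k\}$, where the $\mathcal I_j$ are disjoint open intervals with positive endpoints. Choose $\beta_j\in C_c^\infty(\mathcal I_j)$ with integral $1$, and a function $\chi_*$ with small support which equals $1$ near $0$. For $F\in C^\infty((S^2)^k)$ define
\begin{equation}\label{eq:iota}
 \iota F=F(n_1,\ldots,n_k)\bigotimes_{j=1}^k\beta_j(x_j^0)\,\chi_*(u_j)\,\rd x_j^0\otimes\rd x_j^0 .
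\end{equation}
Then $\widehat{\iota F}=F$. In one variable, let $h'=h-\iota\hat h$ and
\[
 \Xi(x)=\chi_*(u)\int_0^{x^0}h'_{\mu\nu}(s\bar n)\,\bar n^\mu\bar n^\nu\,\rd s .
\]
Since $\widehat{h'}=0$, the function $\Xi$ has compact support in the same time interval as $h$. By construction $h'-\rd\Xi\otimes\rd x^0$ is negligible. Applying this decomposition to one variable after another, we obtain
\begin{equation}\label{eq:slide}
 \cE^{\rm s}_t(h)=\cE^{\rm s}_t(\iota\hat h)+O(t^{-1/2+\delta}).
\end{equation}

\emph{Convergence.} We have
\[
 t\,\frac{\rd}{\rd t}\,\cE^{\rm s}_t(h)=-\sum_{j=1}^k\cE^{\rm s}_t\big((1+x_j\cdot\partial_j)h\big).
\]
Along a ray, $1+x\cdot\partial$ acts as $\partial_s\circ s$, so the transform \eqref{eq:ray} of $(1+x_j\cdot\partial_j)h$ vanishes. By \eqref{eq:slide} the right-hand side is $O(t^{-1/2+\delta})$. Hence $\cE_t(f,h)$ converges at the stated rate, and by \eqref{eq:slide} its limit depends on $h$ only through $\hat h$. All bounds involve finitely many derivatives of $f$ and $h$, so the limit is a distribution. Two products of intervals $\mathcal I_1\times\ldots\times\mathcal I_k$ which overlap give the same distribution. Since the set $\{s_1>\ldots>s_k>0\}$ is connected, the distribution is independent of the intervals.

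Finally, translating $f$ by $x_*$ and $h$ by $x_*/t$ does not change $\cE_t(f,h)$. By \eqref{eq:apriori} and \eqref{eq:size}, the translation of $h$ has an effect $O(t^{-1+\delta})$. This removes the restriction on the support of $f$ and shows that $\cE$ is translation invariant.
\end{proof}

\section{Properties of energy correlators}\label{sec:properties}

\begin{thm}\label{thm:properties}
In every order of perturbation theory, the distribution $\cE$ has the following properties.
\begin{enumerate}[label=(\Alph*),leftmargin=*]
\item H\"older weights: for every $f$ and every $\alpha>0$ we have $|\cE(f,F)|\leq C\|F\|_{C^\alpha}$.
\item Symmetry: $\cE$ is invariant under permutations of $n_1,\ldots,n_k$.
\item Covariance and sharp momentum: $\cE$ is Poincar\'e covariant, almost homogeneous and tempered. For smooth $F$, the Fourier transform of $\cE(x',x;F)$ in $x'-x$ is a smooth function of timelike momenta.
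\end{enumerate}
\end{thm}
\begin{proof}
(A) We may assume that $f$ is supported at positive times. Fix intervals $\mathcal I_j$ which are later than $\supp f$, so that \eqref{eq:apriori} holds for all $t\geq1$. For $\Lambda\geq1$ let
\[
 |F|_\Lambda=\max_{j\leq N+1}\Lambda^{-j}\|\nabla^jF\|_\infty ,
\]
and let $h$ be given by \eqref{eq:iota} with $\chi_*(u)$ replaced by $\chi_*(\Lambda^2u)$. For $t\geq\Lambda^2$ we have $U\leq Ct/\Lambda^2$ and $y\leq C/\Lambda$ on the support of $h_t$. Thus frame derivatives of $\chi_*(\Lambda^2u/t)$ and of $F$ cost no powers of $\Lambda$, and $\|h_t\|_N\leq C|F|_\Lambda$.

In each variable, with $\chi_*$ and $\chi_*'$ evaluated at $\Lambda^2u$, we have
\[
 (1+x\cdot\partial)(\beta\chi_*F)\,\rd x^0=\rd(x^0\beta\chi_*F)-x^0\beta\Lambda^2\chi_*'F\,\rd u-x^0\beta\chi_*\,\rd F+\beta\Lambda^2u\chi_*'F\,\rd x^0 .
\]
Tensor this identity with $\rd x^0$. The first term does not contribute to $\cE^{\rm s}_t$. After rescaling by $t$, the frame norms of the other three terms are at most $C|F|_\Lambda$ times $\Lambda^2/t$, $\Lambda t^{-1/2}$ and $\Lambda^2/t$. For the last term we used that $1/U\leq C\Lambda^2/t$ on its support. Integrating from $t=\Lambda^2$ gives
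\[
 |\cE(f,F)|\leq C|F|_\Lambda\Big(\Lambda^{2\delta}+\int_{\Lambda^2}^\infty\Lambda t^{-1/2+\delta}\,\frac{\rd t}t\Big)\leq C\Lambda^{2\delta}|F|_\Lambda .
\]
A Littlewood--Paley decomposition on $(S^2)^k$ gives $F=\sum_{i\geq0}F_i$ with $|F_i|_{2^i}\leq C2^{-i\alpha}\|F\|_{C^\alpha}$. It remains to choose $\delta<\alpha/2$ and sum over $i$.

(B) Let $F^\sharp$ be obtained from $F$ by exchanging $n_j$ and $n_{j+1}$. Suppose first that on $\supp F$ these two directions lie in disjoint closed caps. Take $\mathcal I_j=\mathcal I_{j+1}$ short, and consider functions $h$ for which $x_j$ and $x_{j+1}$ lie in thin neighbourhoods of the light cone over these caps. The two points are then spacelike separated, so the configurations are admissible. The sliding argument preserves such supports. Hence $\cE_t(f,h)$ converges to a functional of $\hat h$, and by choosing $h$ supported in $\mathcal O_k$ we see that this functional is $\cE$. Locality of the Wightman functions now gives $\cE(f,F)=\cE(f,F^\sharp)$.

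By a partition of unity, $\cE(f,\cdot)$ vanishes on all smooth functions which are odd under the exchange and vanish near $n_j=n_{j+1}$. An arbitrary smooth odd function vanishes at $n_j=n_{j+1}$, so it is a limit of such functions in $C^{1/2}$. The claim follows from (A).

(C) Translation invariance was shown above. Formula \eqref{eq:ray} extends $\hat h$ to a function of $k$ null vectors which is homogeneous of degree $1$ in each of them, and the map $h\mapsto\hat h$ is then Lorentz covariant. Lorentz transformations close to the identity keep $\supp h$ in $\mathcal O_k$, so $\cE$ inherits the covariance of $\Wig$.

Let $d,d'$ be the dimensions of $O,O'$. The function $s\mapsto s^{d+d'+k-8}\cE_{st}(f(\cdot/s),h)$ is a polynomial of bounded degree in $\log s$, and so is its limit as $t\to\infty$. Thus $\cE$ is almost homogeneous in $x'-x$, and therefore tempered.

Its Fourier transform is a distribution in $(p,n_1,\ldots,n_k)$. It satisfies the differential equations which express Lorentz covariance and almost homogeneous scaling. At a timelike $p$, the Lorentz generators and the Euler vector field span all directions in $p$. Hence the wave front set contains no covector over $p$ whose angular components all vanish. Integration with a smooth $F$ therefore gives a smooth function of $p$.
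\end{proof}

Part (A) shows, for example, that the energy flow polynomials~\cite{KMT}, whose weights are products of factors $|n_i-n_j|^\alpha$, have finite expectation values in all orders for every $\alpha>0$. Part (C) covers smooth weights at a fixed centre-of-mass energy, such as those of the Fox--Wolfram moments and of the moments of the $C$-parameter.

\section{Summary and outlook}

We have shown that the Wightman functions of massless QCD determine finite energy correlators in every order of perturbation theory. The construction uses neither scattering states nor a classification of pinch surfaces. Its main estimate, Theorem~\ref{thm:estimate}, holds for arbitrary $G$-invariant observables in place of $\Theta^{\mu\nu}$, and it may be useful for other detectors.

Several questions are not addressed here. We defined the correlators by the operator formula \eqref{eq:formal}, with detectors ordered in time. We did not prove that they equal the sums over dimensionally regularized real and virtual amplitudes which are used in most calculations. Discontinuous weights, and event shapes which are not polynomial in the energy flow, require finer estimates. Massive fields would need a different contour, because their energy travels inside the light cone. Finally, processes with incoming partons involve factorization in addition to cancellation.

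\appendix

\section{Verification of the assumptions}\label{sec:qcd}

Consider a Yang--Mills theory with a compact semisimple gauge group $G$, coupled to massless Dirac fields in a representation without singlets, or to no matter at all. We choose the time-ordered products invariant under $G$ and parity, so {\bf N.S} holds. We use the following known results, in which $\mathsf s$ is the classical BV differential and $(\cdot,\cdot)$ is the antibracket.

\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item For every local functional $\bF$, the anomalous Ward identity
\begin{equation}\label{eq:anom}
 Q\T(\re^{\ri\bF})=\ri\,\T\big(\re^{\ri\bF}\otimes(Q\bF+\tfrac12(\bF,\bF)+\mathfrak A(\bF))\big)
\end{equation}
holds off shell. The anomaly $\mathfrak A$ is local and of order $\hbar$. It respects dimensions and symmetries and raises the ghost number by one~\cite{Hol,Frob}.
\item If the class of the anomaly in $H^{1,4}(\mathsf s|\rd)$ vanishes, the products can be normalized so that $\mathfrak A(\int\cL(g))$ vanishes wherever $g\equiv1$, and so that a factor linear in the dynamical fields is inserted by Wick contraction. The linearization $q=\mathsf s+O(\hbar)$ of the right-hand side of \eqref{eq:anom} at $\int\cL(1)$ is then a differential which commutes with spacetime derivatives~\cite{Hol,Frob}.
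\item For semisimple $G$ the only possible anomaly is the chiral one, which is odd under parity. The cohomology $H(\mathsf s)$ on field polynomials is the product of the Lie algebra cohomology with the gauge-invariant polynomials modulo the field equations. In particular $H^1(\mathsf s)=H^2(\mathsf s)=0$, and $H^3(\mathsf s)$ has no element of dimension $1$~\cite{BBH}.
\end{enumerate}

The references treat $\bar c$, the Nakanishi--Lautrup field and their antifields as separate variables. Functionals of the variables of Section~\ref{sec:setting} are closed under $Q$, $\T$ and the antibracket, and hence, by induction in \eqref{eq:anom}, under $\mathfrak A$. Thus (1)--(3) give {\bf N.BRST}. Induction on the order in $\hbar$ shows that the vanishing statements in (3) also hold for $q$, and that every gauge-invariant polynomial is the classical part of an observable. For polynomials which start at quadratic order, such as the quark currents, the corrections are of order $\hbar e^2$. This is seen by rescaling the fields by $e$, since there are no linear $G$-invariant polynomials.

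\begin{lem}
The Noether current of translations can be chosen so that it is an energy--momentum tensor in the sense of Definition~\ref{def:obs}.
\end{lem}
\begin{proof}
We first use the variables of the references, in which the antifields $\Phi^*$ are external and the propagator of the fields $\Phi$ is a Green function of the free equations. Let $\cN_\nu=\sum\pm\Phi^*\partial_\nu\Phi$ be the generator of translations in the antibracket. Let $\cN(\xi)=\int\xi^\nu\cN_\nu$, where $\xi$ has compact support and is constant near $\supp\bF$.

The functional $\cN(\xi)$ is linear in $\Phi$, and $Q\cN(\xi)$ is supported away from $\supp\bF$. So both are inserted in $\T(\re^{\ri\bF})$ by substituting $\hat\Phi=\Phi+P\,\delta/\delta\Phi$ for $\Phi$. Since $P$ is a Green function, the commutators $[Q,\hat\Phi]$ and $[Q,\Phi^*]$ differ from the substituted expressions for $Q\Phi$ and $Q\Phi^*$ by $\pm\ri\,\delta/\delta\Phi^*$ and $\pm\ri\,\delta/\delta\Phi$. The part of \eqref{eq:anom} which is linear in $\cN(\xi)$ therefore reduces to
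\[
 \big(\T(\re^{\ri\bF}),\cN(\xi)\big)=\ri\,\T\Big(\re^{\ri\bF}\otimes\big((\bF,\cN(\xi))+\mathfrak A'(\bF)\cN(\xi)\big)\Big).
\]
The antibracket with $\cN(\xi)$ translates all fields, and $\T$ is translation covariant. Hence $\mathfrak A'(\bF)\cN(\xi)=0$. By the locality of $\mathfrak A$, the polynomial $q\cN_\nu$ differs from $\mathsf s\cN_\nu$ by a divergence, so it is itself a divergence. The additional variables form contractible pairs for $\mathsf s$. After adding to $\cN_\nu$ a $q$-exact term and a divergence, we may thus assume that it depends only on the variables of Section~\ref{sec:setting}.

In the notation of forms we have $q\cN=\rd\Omega_3$, where $\Omega_3$ is the Noether current. The algebraic Poincar\'e lemma gives, up to signs,
\[
 q\Omega_3=\rd\Omega_2,\qquad q\Omega_2=\rd\Omega_1,\qquad q\Omega_1=\rd\Omega_0,\qquad q\Omega_0=0 .
\]
Here $\Omega_j$ is a vector-valued $j$-form of ghost number $3-j$ and dimension $j+1$. By (3) we find successively $\Omega_0=q\Xi_0$, $\Omega_1-\rd\Xi_0=q\Xi_1$ and $\Omega_2-\rd\Xi_1=q\Xi_2$. Then $\Theta=\Omega_3-\rd\Xi_2$ satisfies $q\Theta=0$ and $\rd\Theta=q\cN$. In each order these equations are solved in finite-dimensional spaces, so all choices can be made Lorentz covariant and $G$-invariant.
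\end{proof}

In models without gauge fields there are no polynomials of positive ghost number. Hence {\bf N.BRST} follows from \eqref{eq:anom} alone, and $q\Omega_3=0$ holds automatically. Condition {\bf N.S} is satisfied in the $\varphi^4$ model by the symmetry $\varphi\mapsto-\varphi$. In the Yukawa model it is satisfied by the group generated by the fermion parity and the discrete chiral symmetry.

\end{document}
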